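\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\renewcommand\P{\mathbf{P}}
\newcommand\E{\mathbf{E}}
\newcommand\eps{\varepsilon}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\tr{\operatorname{tr}}
\newcommand\ran{\operatorname{ran}}
\newcommand\Col{\mathsf{C}}
\newcommand\Row{\mathsf{R}}
\newcommand\cA{\mathcal{A}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cM{\mathcal{M}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\good{1_{\mathrm{good}}}
\newcommand\ent{\mathbf{h}}
\newcommand\Ent{\mathbf{H}}
\newcommand\MI{\mathbf{I}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The logarithmic law for regular digraphs]{Random regular digraphs: The logarithmic law for the determinant and the characteristic polynomial}
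\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The logarithm of the absolute determinant of a random matrix with independent entries is known to be asymptotically gaussian. We prove the corresponding law for the adjacency matrix $A_n$ of a random $d$-regular digraph of fixed degree $d\geq 3$. After subtracting $\frac n2\log\frac{(d-1)^{d-1}}{d^{d-2}}-\frac14\log n$, the quantity $\log|\det A_n|$ is asymptotically normal with variance $\frac12\log n$. More generally, we show that $\log|\det(A_n-z)|$ has log-correlated gaussian fluctuations in the bulk of the spectrum, at all scales down to the eigenvalue spacing.

The proof exposes the edges one at a time and writes the determinant as a product of pivots of a Markov chain of orthogonal projections. All but boundedly many pivots are controlled by a stochastic Riccati equation. For the remaining ones we use the Brascamp--Lieb inequality to show that left and right approximate eigenvectors have independent gaussian entries.
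\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix an integer $d\geq 2$, and let $A_n$ be the adjacency matrix of a uniformly random $d$-regular digraph on $n$ vertices. Thus $A_n$ is uniform among the $n\times n$ zero-one matrices with exactly $d$ ones in each row and column. Loops may be either allowed or forbidden; our results hold in both models. We are interested in the size of $\det A_n$, and more generally of $\det(A_n-z)$ for $z\in\C$.

The model case is a matrix $M_n$ with independent real entries of mean zero and variance $1/n$. Under mild moment hypotheses one has the \emph{logarithmic law}
\begin{equation}\label{iid}
\frac{\log|\det M_n|+\frac n2+\frac14\log n}{\sqrt{\frac12\log n}}\to N(0,1)
\end{equation}
in distribution. For gaussian entries this follows by writing $(\det M_n)^2$ as a product of independent chi-square variables; the general case is due to Girko \cite{girko}, Nguyen and Vu \cite{NV}, and Bao, Pan and Zhou \cite{BPZ}. As $z$ varies over the unit disk, $\log|\det(M_n-z)|$ behaves like a log-correlated gaussian field. See \cite{RV} for the complex gaussian ensemble, and \cite{CES,CL} for general entries.

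Much less is known for matrices of bounded degree. Huang \cite{huang} and M\'esz\'aros \cite{meszaros} showed that $\det A_n\neq0$ with probability $1-o(1)$ when $d\geq3$. The problem of estimating the determinant of a random regular graph and finding its limiting law is raised, in the undirected setting, in Vu's survey \cite[Question 6.7]{vu}. Recently He and Huang \cite{HH}, building on work of Adhikari and Dembo \cite{AD}, proved that the eigenvalues of $A_n$ follow the \emph{oriented Kesten--McKay law}, which has density $\frac{d^2(d-1)}{\pi(d^2-|z|^2)^2}$ on the disk $|z|<\sqrt d$. On this disk its logarithmic potential is
\begin{equation}\label{U}
U(z):=\frac12\log d+\frac{d-1}2\log\frac{d(d-1)}{d^2-|z|^2}.
\end{equation}
Their proof shows that $\log|\det(A_n-z)|=nU(z)+o(n)$ in probability at gaussian rational points $z$ of the disk that are not gaussian integers. The fluctuations of $\log|\det(A_n-z)|$ were determined for $|z|>\sqrt d$ by Coste, Lambert and Zhu \cite{CLZ}, for sums of random permutation matrices. There they are of order one and not gaussian. The fluctuations inside the disk are left open in \cite{CLZ}.

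Our first result is the analogue of \eqref{iid}.

\begin{theorem}[Logarithmic law]\label{main}
Let $d\geq3$ be fixed. Then, in distribution,
$$\frac{\log|\det A_n|-\frac n2\log\frac{(d-1)^{d-1}}{d^{d-2}}+\frac14\log n}{\sqrt{\frac12\log n}}\to N(0,1).$$
\end{theorem}

We are not aware of an earlier proof even of the exponential growth rate of $|\det A_n|$. Theorem \ref{main} is the case $\ell=1$, $z_1=0$ of the following result. Let $\cD$ be the disk $\{|z|<\sqrt d\}$, with the origin removed if $d=2$, and set
$$\lambda(z,w):=\log\frac1{|z-w|^2+1/n}.$$

\begin{theorem}[Log-correlated fluctuations in the bulk]\label{field}
Let $d\geq2$ and $\ell\geq1$ be fixed. Let $z_1,\dots,z_\ell$ be points, which may depend on $n$, in a fixed compact subset of $\cD$. Suppose that the limits
$$\Sigma_{tt'}:=\lim_{n\to\infty}\frac{\lambda(z_t,z_{t'})+\lambda(z_t,\overline{z_{t'}})}{4\log n}$$
exist. Then the random vector
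$$\left(\frac{\log|\det(A_n-z_t)|-nU(z_t)+\frac14\lambda(z_t,\overline{z_t})}{\sqrt{\log n}}\right)_{t=1}^{\ell}$$
converges in distribution to the centered gaussian vector with covariance $\Sigma$.
\end{theorem}

For instance, at a fixed non-real point the variance is $\frac14\log n$ and the centering has no logarithmic correction. Two points at distance $n^{-\alpha}$ from each other, with $0\leq\alpha\leq\frac12$, that stay away from the real axis on the same side of it, have limiting correlation $2\alpha$.

\begin{remark}
The excluded case $d=2$, $z=0$ is degenerate. The bipartite graph defined by $A_n$ is then a union of cycles. With probability $1-o(1)$ one of them has length divisible by four, and this forces $\det A_n=0$.
\end{remark}

\begin{remark}
The determinant of the uniform $d$-regular bipartite graph on $n+n$ vertices is $\pm(\det A_n)^2$, with loops allowed in $A_n$. Theorem \ref{main} therefore answers the directed and bipartite forms of Vu's question. We do not treat non-bipartite graphs, the edge $|z|=\sqrt d$, or convergence of the field as a random distribution.
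\end{remark}

\section{Main ideas and outline of the argument}\label{outline}

The proofs of \eqref{iid} expose the matrix row by row and apply a martingale central limit theorem. They rely on each row being a sum of many small independent contributions, which fails here. We retain the martingale structure but change the recursion. The technique of reading a shifted log-determinant off a nonlinear stochastic difference equation, and controlling its deviation from equilibrium by martingales, appears in the work of Tao and Vu \cite[Section 9]{TV} on gaussian matrices in Hessenberg form. Our recursion takes values in orthogonal projections.

We use the configuration model \cite{wormald}. Put $N:=dn$, and give each vertex $d$ \emph{column stubs} and $d$ \emph{row stubs}. Time runs downwards from $N$ to $0$. At stage $k$ there is a set $\Col$ of $k$ unmatched column stubs and a set $\Row$ of $k$ unmatched row stubs. \emph{Step $k$} chooses $i_k\in\Col$ and $j_k\in\Row$ independently and uniformly, and joins them into an edge $e_k$. Let $A_{vv'}$ be the number of edges joining a row stub of $v$ to a column stub of $v'$. Conditioned on having no multiple edges (and no loops, if these are forbidden), $A$ has the law of $A_n$.

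For $z\in\cD$ define
$$a:=\frac{d(d-1)}{d^2-|z|^2},\qquad b:=\frac{d-|z|^2}{d^2-|z|^2},\qquad s:=\sqrt{ab}.$$
One checks that
\begin{equation}\label{ab}
a+b=1,\quad d^2b+a|z|^2=d,\quad 0<b<a,\quad da>1,\quad e^{2U(z)}=da^{d-1}.
\end{equation}
On the $2d$ stubs of a vertex, with the column stubs listed first, consider the subspace
\begin{equation}\label{star}
\big\{(\sqrt b\,\psi_0,\dots,\sqrt b\,\psi_0;\sqrt a\,\psi_1,\dots,\sqrt a\,\psi_d):\ \psi_1+\dots+\psi_d=z\psi_0\big\}.
\end{equation}
Let $P_N$ be the orthogonal projection onto the direct sum of these subspaces. Let $D$ be the diagonal matrix equal to $b$ on column stubs and $a$ on row stubs. The weights are chosen so that $D$ is the diagonal of $P_N$.

We define matrices $P_k=P_k(z)$, indexed by the unmatched stubs, as follows. Write $H=H_k:=(P_k-D)/s$ and $B:=\{i,j\}=\{i_k,j_k\}$, and let the subscript $\circ$ refer to the other unmatched stubs. Put
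$$\sigma:=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad p=p_k:=H_{ij},\qquad y_l:=H_{ll}.$$
The $k$th \emph{pivot} is
\begin{equation}\label{pivot}
\rho=\rho_k:=|\det(\sigma-H_{BB})|=\big||1-p|^2-y_iy_j\big|.
\end{equation}
If $\rho_k\neq0$, we set
\begin{equation}\label{rec}
H_{k-1}:=H_{\circ\circ}+H_{\circ B}\Gamma H_{B\circ},\qquad\Gamma:=(\sigma-H_{BB})^{-1},
\end{equation}
and otherwise we set $P_{k-1}:=0$. Each $P_k$ turns out to be an orthogonal projection.

\subsection{Key propositions}
The recursion computes the determinant exactly.

\begin{proposition}[Product formula]\label{product}
One has $0\leq\rho_k\leq s^{-2}$ for all $k$, and
$$|\det(A-z)|^2=e^{2nU(z)}\rho_1\cdots\rho_N.$$
\end{proposition}

We expect the entries of $H_k$ to have size $k^{-1/2}$, so that $\frac12\log\rho_k\approx-\Re p_k-\frac12\Re p_k^2$. With $\E_k$ denoting expectation conditioned on the steps before step $k$, define the martingale sum
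$$\cM(z):=-\sum_{k=1}^N(\Re p_k(z)-\E_k\Re p_k(z)).$$
Write $\langle\cM(z),\cM(w)\rangle$ for the sum of the conditional covariances of the summands, and put $\cZ:=\{z_1,\overline{z_1},\dots,z_\ell,\overline{z_\ell}\}$.

\begin{proposition}[All but the last pivots]\label{early}
Let $\eps>0$, and let $k_0$ be fixed and sufficiently large. With probability at least $1-\eps-o(1)$ one has, for all $z,w\in\cZ$,
\begin{align}
\tfrac12\sum_{k>k_0}\log\rho_k(z)&=\cM(z)-\tfrac14\lambda(z,\overline z)+O(\log^{1/4}n),\label{early1}\\
\langle\cM(z),\cM(w)\rangle&=\tfrac14\lambda(z,w)+\tfrac14\lambda(z,\overline w)+O(\log^{1/4}n).\label{early2}
\end{align}
\end{proposition}

The mechanism is that the block sums of every Hadamard product of the matrices $H_k(z)$ approximately solve one and the same $2\times2$ Riccati equation $\dot X=X^2-X$, in the time $\log(N/k)$. For the product that governs the covariance at $z$ and $w$, the solution stays near an unstable equilibrium until $k\approx N|z-w|^2$ and then decays. This produces the kernel $\lambda$.

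The last few steps are not small perturbations, and any one of them could in principle destroy the determinant.

\begin{proposition}[The last pivots]\label{late}
Let $\eps>0$, and let $k_0$ be fixed and sufficiently large. For each $z\in\cZ$, one has $\rho_1\cdots\rho_{k_0}\geq1/\log n$ with probability at least $1-\eps-o(1)$.
\end{proposition}

We prove this by passing to a limit and switching two edges. He and Huang \cite{HH} also use transpositions, together with finite field estimates, to bound the least singular value. We need a far stronger lower bound than theirs, and our input is the following description of approximate eigenvectors. The \emph{edge distribution} of $\psi,\chi\in\C^n$ is the probability measure $\frac1N\sum_{v,v'}A_{vv'}\delta_{(\psi_{v'},\chi_v)}$ on $\C^2$. A \emph{gaussian} measure on $\C\cong\R^2$ may have any covariance, including a degenerate one.

\begin{proposition}[Approximate eigenvectors]\label{waves}
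Let $z_n\to z\in\cD$. Let $\nu$ be a probability measure on $\C^2$ with finite second moments that is not a product of two centered gaussian measures. Then $\nu$ has a weak neighborhood $\mathcal U$ such that, with probability $1-o(1)$, there is no pair $\psi,\chi$ with edge distribution in $\mathcal U$ for which $(A-z_n)\psi$ and $(A^T-z_n)\chi$ each have at most $\sqrt n$ non-zero coordinates.
\end{proposition}

This is a directed, two-sided analogue of a theorem of Backhausz and Szegedy \cite{BS}, and we follow their method of adding noise and counting labelings by entropy. (That method is combined with switchings for undirected graphs in \cite{HHW}.) In the directed case the resulting inequality turns out to be the equality case of a Brascamp--Lieb inequality whose exponents are $a$ and $db$.

\section{Notation}

We write $X=O(Y)$ or $X\ll Y$ if $|X|\leq CY$, where $C$ does not depend on $n$ or $k$, and $X\asymp Y$ if $X\ll Y\ll X$. Constants may depend on $d$, $\ell$, the compact set in Theorem \ref{field}, and the integer $r$ chosen in Section \ref{riccati}. We let $\cF_k$ be the $\sigma$-algebra generated by the steps $N,\dots,k+1$, so that $\E_k=\E(\cdot\mid\cF_k)$.

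The operator norm is $\|\cdot\|$, and a matrix is \emph{bounded} if its operator norm is $O(1)$. The Hadamard product is $\odot$. By Schur's inequality $\|M\odot M'\|\leq\|M\|\|M'\|$, Hadamard products of bounded matrices are bounded.

\section{The elimination process}

The next lemma is essentially the rule for conditioning a determinantal measure; see \cite{lyons}.

\begin{lemma}[Schur complements of projections]\label{schur}
Let $P$ be an orthogonal projection on $\C^\Lambda$. Let $B\subset\Lambda$, let $W$ be an orthogonal projection on $\C^B$, and put $M:=P_{BB}-W$.
\begin{itemize}
\item[(i)] If $\xi\in\C^B$ and $M\xi=0$, then $P\xi=W\xi$ in $\C^\Lambda$.
\item[(ii)] If $M$ is invertible, then $P':=P_{\circ\circ}-P_{\circ B}M^{-1}P_{B\circ}$ is an orthogonal projection of rank $\operatorname{rank}P-\dim\ker W$. The \emph{extension} map
$$u\mapsto\hat u:=(-M^{-1}P_{B\circ}u,\ u)$$
is a bijection from $\ran P'$ to $\{x\in\ran P:x_B\in\ran W\}$, and from $\ker P'$ to $\{x\in\ker P:x_B\in\ker W\}$.
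\end{itemize}
\end{lemma}

\begin{proof}
For (i), put $\xi_1:=W\xi$ and $\xi_2:=\xi-\xi_1$. Then
$$0=\Re\langle\xi_2-\xi_1,M\xi\rangle=\|P\xi_2\|^2+\|(1-P)\xi_1\|^2.$$

For (ii), write $\hat u=(\xi,u)$, so that $P\hat u=(W\xi,P'u)$. The identity $\|P\hat u\|^2=\langle\hat u,P\hat u\rangle$ gives $\|P'u\|^2=\langle u,P'u\rangle$, so $P'$ is a projection. A vector $x$ in either target space obeys $Mx_B+P_{B\circ}x_\circ=0$. It is therefore the extension of $x_\circ$, and $P'x_\circ=(Px)_\circ$. Conversely, $P\hat u$ and $\hat u-P\hat u$ lie in the two target spaces and restrict to $P'u$ and $u-P'u$. Finally, the target spaces have dimensions at least $\operatorname{rank}P-\dim\ker W$ and $\dim\ker P-\operatorname{rank}W$. These numbers sum to $|\Lambda\setminus B|$, so equality holds.
\end{proof}

From now on $W$ denotes the projection that acts on each edge $\{i,j\}$ as the projection onto $(\sqrt b,\sqrt a)$. On an edge it equals $D+s\sigma$. Thus \eqref{rec} is the operation in Lemma \ref{schur}(ii), and $P_k$ is either zero or a projection of rank $k$. (If $P_k=0$ then $\rho_k=0$.) For $K>k\geq0$ we have
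\begin{equation}\label{minor}
\rho_{k+1}\cdots\rho_K=s^{-2(K-k)}\,|\det(P_K-W)_{e_{k+1}\cup\dots\cup e_K}|.
\end{equation}
This is Gaussian elimination when no pivot vanishes. If one does, both sides are zero by Lemma \ref{schur}(i). In particular, $P_k$ depends only on the set of edges already formed, and not on their order.

\begin{proof}[Proof of Proposition \ref{product}]
The bound on $\rho_k$ holds because $\|P_{BB}-W\|\leq1$. Let $Q,Q'$ be isometries from $\C^N$ onto $\ran P_N$ and $\ker W$, and let $F$ be the square matrix $(Q\ Q')$. Then $P_N-W=FF^*-1$ has the same determinant as $F^*F-1$. Hence
\begin{equation}\label{angles}
|\det(P_N-W)|=|\det Q'^*Q|^2=s^{2N}|\det\partial Q|^2,\qquad(\partial x)_m:=\frac{x_{j_m}}{\sqrt a}-\frac{x_{i_m}}{\sqrt b}.
\end{equation}
By \eqref{ab}, the space \eqref{star} at a vertex $v$ is the orthogonal sum of the line through the unit vector $u_v:=(\sqrt b\,\mathbf 1;\sqrt a\frac zd\mathbf 1)$ and the space of zero-sum vectors on the row stubs of $v$. Index the edges by their row stubs. Then $\partial$ multiplies the zero-sum vectors by $a^{-1/2}$. The component of $\partial u_{v'}$ along the constant unit vector on the row stubs of $v$ is $d^{-1/2}(z-A)_{vv'}$. Therefore
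$$|\det\partial Q|^2=(da^{d-1})^{-n}|\det(A-z)|^2,$$
and the claim follows from \eqref{minor} and \eqref{ab}.
\end{proof}

The same decomposition shows that $H_N$ is block diagonal, with blocks
\begin{equation}\label{initial}
\begin{pmatrix}\sqrt{b/a}\,(J-1)&\frac{\overline z}dJ\\[2pt] \frac zdJ&-\sqrt{b/a}\,(J-1)\end{pmatrix},
\end{equation}
where $J$ is the $d\times d$ all-ones matrix. Its entries are at most $\theta_0$ in magnitude, for some constant $\theta_0<1$.

Each $H_k(z)$ is Hermitian and bounded, and $H_k(\overline z)=\overline{H_k(z)}$. When $P_k\neq0$, the identities $P_k^2=P_k$ and $\tr P_k=k$ give
\begin{equation}\label{ward}
(H^2)_{ll}=1\pm\frac{a-b}sy_l,\qquad I:=\sum_{l\in\Col}y_l=-\sum_{l\in\Row}y_l,
\end{equation}
with the plus sign for $l\in\Col$ and the minus sign for $l\in\Row$.

\section{From the key propositions to the main theorem}

We now prove Theorem \ref{field}. By Propositions \ref{product}, \ref{early} and \ref{late}, and since $\eps$ is arbitrary, in the configuration model we have
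\begin{align*}
\log|\det(A-z_t)|-nU(z_t)+\tfrac14\lambda(z_t,\overline{z_t})&=\cM(z_t)+o(\sqrt{\log n}),\\
\langle\cM(z_t),\cM(z_{t'})\rangle&=(\Sigma_{tt'}+o(1))\log n
\end{align*}
in probability. These statements survive conditioning on the event $\mathcal S$ that the digraph is simple, because $\P(\mathcal S)\gg1$.

Put $m:=\lfloor N/\log n\rfloor$, and let $\mathcal S'\in\cF_m$ be the event that $e_{m+1},\dots,e_N$ form a simple digraph. The expected number of loops and parallel pairs is $O(1)$, and the edges appear in uniformly random order. Thus $\P(\mathcal S'\setminus\mathcal S)=O(m/N)$, and we may condition on $\mathcal S'$ instead of $\mathcal S$.

Since $\E_k|p_k|^2\ll1/k$, the steps $k>m$ contribute $O(\log\log n)$ to the variance of $\cM$ and to its conditional covariances, so they may be discarded. The remaining summands are bounded, and they are still martingale differences after conditioning on $\mathcal S'$. The martingale central limit theorem \cite[Corollary 3.1]{HaH}, applied to linear combinations of the $\cM(z_t)/\sqrt{\log n}$, finishes the proof.

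\section{One step of the recursion}\label{onestep}

Put $\theta:=(1+\theta_0)/2$. Call step $k$ \emph{good} if
$$|p|\leq\theta\quad\text{and}\quad|y_iy_j|\leq\tfrac12(1-\theta)^2\qquad\text{for every }z\in\cZ.$$
At a good step $\rho\geq\frac12(1-\theta)^2$, and
\begin{equation}\label{Gamma}
\Gamma=\frac1\rho\begin{pmatrix}y_j&1-p\\1-\overline p&y_i\end{pmatrix}=\sigma+\sigma H_{BB}\sigma+O(\|H_{BB}\|^2).
\end{equation}
We measure the diagonal of $H$ by
$$Y:=\sum_ly_l^2,\qquad L:=1+\sum_{z\in\cZ}(Y(z)+I(z)^2).$$

Throughout this section we condition on $\cF_k$, and assume that $P_k(z)\neq0$ for all $z\in\cZ$ and that $L\leq\sqrt k$. Primes refer to stage $k-1$. If $M,M'$ are bounded matrices and $u,v$ have entries $O(1)$, all $\cF_k$-measurable, then
\begin{equation}\label{avg}
\E|M_{ij}|^2,\quad\E M_{ij}u_iv_j,\quad\E\sum_l|M_{li}|^2|M'_{lj}|^2\quad\text{are all }O(1/k).
\end{equation}
As $i,j$ are independent, $\E y_i^2y_j^2\leq Y^2/k^2\leq1/k$. Putting $\delta:=\max_{z\in\cZ}\|H_{BB}\|$, we deduce
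\begin{equation}\label{small}
\E(|p|+|y_iy_j|)^2\ll1/k,\qquad\P(\text{not good})\ll1/k,\qquad\E\delta^2\ll L/k.
\end{equation}

For a tuple $(w_1,\dots,w_t)$ in $\cZ$ of fixed length, let $K:=H(w_1)\odot\dots\odot H(w_t)$. Its \emph{block sum} is the bounded multiple $S$ of $k$ given by the Hermitian $2\times2$ matrix
$$S^{\alpha\alpha'}:=\sum_{l\in\alpha,\,m\in\alpha'}K_{lm},\qquad\alpha,\alpha'\in\{\Col,\Row\};$$
thus $\|S\|\ll k$.

\begin{lemma}[Block sums]\label{block}
We have $\good(S'-S)=\xi+\xi'$, where
$$\E\xi=-\frac{2S}k+\frac{S\sigma S}{k^2},\qquad\E\|\xi\|^2\ll1,\qquad\E\|\xi'\|\ll\sqrt{L/k}.$$
\end{lemma}

\begin{proof}
Let $u_l^\alpha:=\sum_{m\in\alpha}K_{lm}$. These row sums have mean square $O(1)$, because $K$ is bounded. With $l(\Col):=i$ and $l(\Row):=j$, set
$$\xi^{\alpha\alpha'}:=-u^{\alpha'}_{l(\alpha)}-\overline{u^\alpha_{l(\alpha')}}+\overline{u_i^\alpha}u_j^{\alpha'}+\overline{u_j^\alpha}u_i^{\alpha'}.$$
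The claims about $\xi$ follow from the independence of $i$ and $j$. Steps that are not good contribute $O(k^{-1/2})$ to $\E\|\xi'\|$ by Cauchy--Schwarz, so we consider a good step.

Suppose that $t=1$, and write $|u_l|:=|u_l^\Col|+|u_l^\Row|$. Summing \eqref{rec} over a block and using \eqref{Gamma} gives
$$\|\xi'\|\ll\delta(1+|u_i|)(1+|u_j|)+|y_j||u_i|^2+|y_i||u_j|^2.$$
This has expectation $O(\sqrt{L/k})$, by Cauchy--Schwarz and independence.

Now suppose that $t\geq2$. Put $\hat H:=H+H_{\cdot i}H_{j\cdot}+H_{\cdot j}H_{i\cdot}$, and let $\hat K$ be the corresponding Hadamard product. The matrix $H'-\hat H_{\circ\circ}$ has trace norm $O(\delta)$. Hence replacing a factor $H'$ by $\hat H_{\circ\circ}$ changes a block sum by $O(\delta)$, the product of the other factors being bounded. Also, rows $i,j$ of $\hat H$ differ from those of $H$ by $O(\delta)$ in $\ell^2$. It follows that
$$S'^{\alpha\alpha'}=\sum_{l\in\alpha,\,m\in\alpha'}\hat K_{lm}-u^{\alpha'}_{l(\alpha)}-\overline{u^\alpha_{l(\alpha')}}+O(\delta).$$
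The sum here expands into terms
$$\sum_{l\in\alpha,\,m\in\alpha'}F^0_{lm}\,F^1_{li}F^1_{jm}\,F^2_{lj}F^2_{im},$$
where $F^0,F^1,F^2$ are the Hadamard products over the parts of a partition of the $t$ factors, and an empty product is the all-ones matrix. The three trivial partitions give $S^{\alpha\alpha'}$ and the last two terms of $\xi$. If exactly two parts are non-empty, the term is bounded by a constant times an $(i,j)$ or $(j,i)$ entry of a bounded matrix. If all three are non-empty, it is $O((\sum_l|F^1_{li}|^2|F^2_{lj}|^2)^{1/2})$. In either case its expected size is $O(k^{-1/2})$, by \eqref{avg}.
\end{proof}

The tuples $(z,\overline w)$ play a special role. For them, we write $S/k$ in the basis $(1,1)/\sqrt2$, $(1,-1)/\sqrt2$ as
$$\begin{pmatrix}1-g&\omega\\\overline\omega&h\end{pmatrix}.$$
With $H=H(z)$ and $\tilde H=H(w)$, we have $kg=k-\frac12\tr H\tilde H$. By \eqref{ward},
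\begin{equation}\label{gpos}
\|H-\tilde H\|_{HS}^2=4kg+O(L),\qquad\text{so}\qquad g\geq-O(L/k).
\end{equation}
The quantity that we ultimately need is
\begin{equation}\label{beta}
\beta(z,w):=k\,\Re\E\,p(z)\overline{p(w)}=\Re S^{\Col\Row}/k=\tfrac12(1-g-h).
\end{equation}

\begin{lemma}[The diagonal]\label{diag}
Let $z\in\cZ$, let $q:=\frac1k\sum_{l,m}|H_{lm}|^4$, and let $\omega,h$ refer to the tuple $(z,\overline z)$. Then
\begin{align*}
\E\good Y'&\leq\Big(1-\frac1{2k}+O\Big(\frac qk\Big)\Big)Y+O\Big(\frac1k\Big),\\
\E\good I'^2&\leq\Big(1-\frac1k+O\Big(\frac{|\omega+h|}k\Big)\Big)I^2+O\Big(\frac{1+Y}k\Big).
\end{align*}
\end{lemma}

\begin{proof}
At a good step we have $\rho^{-1}=1+O(|p|+|y_iy_j|)$, and for $l\notin B$
\begin{equation}\label{dy}
y_l'-y_l=\Gamma_{ii}|H_{li}|^2+\Gamma_{jj}|H_{lj}|^2+2\Re\,\Gamma_{ij}H_{li}H_{jl}.
\end{equation}
Let $T$ be a bounded real diagonal matrix, and put $M:=HTH$. Then
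\begin{multline}\label{dT}
\sum_{l\notin B}T_{ll}(y'_l-y_l)=y_jM_{ii}+y_iM_{jj}+2\Re M_{ji}\\+O\big((|p|+|y_iy_j|)(\|H_{BB}\|+|M_{ji}|)\big).
\end{multline}
We have $\E y_i=I/k=-\E y_j$ and $\E\|H_{BB}\|^2\ll(1+Y)/k$. By \eqref{avg} and \eqref{small}, the expectation of $\good$ times \eqref{dT} is therefore
\begin{equation}\label{meanT}
\frac I{k^2}\Big(\sum_{l\in\Row}M_{ll}-\sum_{l\in\Col}M_{ll}\Big)+O\Big(\frac{1+\sqrt Y}k\Big).
\end{equation}

First take $T_{ll}=y_l$. The bracket in \eqref{meanT} is $O(\sum_l|y_l|)=O(\sqrt{kY})$, and $|I|\leq\sqrt k$, so \eqref{meanT} is $O((1+\sqrt Y)/k)$. By \eqref{dy} and \eqref{avg},
$$\E\good\sum_{l\notin B}(y'_l-y_l)^2\ll(qY+1)/k.$$
Deleting $i$ and $j$ lowers $Y$ by $y_i^2+y_j^2$, which has mean $Y/k$. Thus
$$\E\good(Y'-Y)\leq-Y/k+O((qY+1+\sqrt Y)/k),$$
which gives the first claim.

Next let $T$ be the indicator of $\Col$. The bracket in \eqref{meanT} is now $S^{\Col\Row}-S^{\Col\Col}=-k(\omega+h)$. Allowing for the deletion of $y_i$, we obtain
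$$\E\good(I'-I)=-(1+\omega+h)I/k+O((1+\sqrt Y)/k).$$
By \eqref{dT}, $\E\good(I'-I)^2\ll(1+Y)/k$. The second claim follows on expanding the square.
\end{proof}

To reach all scales we need a sharper form of Lemma \ref{block} for $g$.

\begin{lemma}[The unstable direction]\label{unstable}
For the tuple $(z,\overline w)$, put $\Delta:=\good((k-1)g'-kg)$. Then $\Delta=O(1)$, and
$$\E\Delta=|\omega|^2-g^2+O(L/k),\qquad\E\Delta^2\ll g^2+L/k.$$
\end{lemma}

\begin{proof}
Put $R:=(H\tilde H)_{BB}$. At a good step, \eqref{rec} gives
\begin{align*}
\tr H'\tilde H'={}&\tr H_{\circ\circ}\tilde H_{\circ\circ}+\tr\Gamma H_{B\circ}\tilde H_{\circ\circ}H_{\circ B}+\tr\tilde\Gamma\tilde H_{B\circ}H_{\circ\circ}\tilde H_{\circ B}\\
&+\tr\Gamma H_{B\circ}\tilde H_{\circ B}\tilde\Gamma\tilde H_{B\circ}H_{\circ B}.
\end{align*}
Up to errors $O(\delta^2)$ we have
\begin{gather*}
\tr H_{\circ\circ}\tilde H_{\circ\circ}=\tr H\tilde H-2\Re\tr R,\qquad H_{B\circ}\tilde H_{\circ B}=R,\\
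H_{B\circ}\tilde H_{\circ\circ}H_{\circ B}=(H\tilde HH)_{BB}-H_{BB}R^*-RH_{BB},
\end{gather*}
and similarly with $H,\tilde H$ exchanged. Insert \eqref{Gamma}, and expand to first order in the diagonal entries of $H_{BB},\tilde H_{BB}$ and the off-diagonal entries of all the $2\times2$ blocks. The result is
$$\Delta=\good\big(-\Re\,(\overline{R_{ii}}-1)(R_{jj}-1)+\xi\big),$$
where $\xi$ is a sum of $O(1)$ terms of three kinds.
\begin{itemize}
\item Terms $M_{ij}u_iv_j$ as in \eqref{avg}, and their conjugates.
\item Constant multiples of $y_j(H\tilde HH)_{ii}$ and $y_i(H\tilde HH)_{jj}$, and their analogues with $H,\tilde H$ exchanged. These have mean $O(L/k)$, by independence and \eqref{ward}.
\item Terms $O(\delta^2+|M_{ij}|^2)$ with $M$ bounded.
\end{itemize}
All these terms are $O(1)$. Hence both $\E\good\xi$ and $\E\good\xi^2$ are $O(L/k)$.

Since $R_{ll}$ is a full row sum of $K$, we have $\E R_{ii}=1-g+\overline\omega$ and $\E R_{jj}=1-g-\overline\omega$. By independence and \eqref{small}, this gives the formula for $\E\Delta$. Finally, \eqref{ward} shows that $|R_{ll}-1|\ll|y_l|+\|(H-\tilde H)_{\cdot l}\|$. By \eqref{gpos}, both $R_{ii}-1$ and $R_{jj}-1$ have mean square $O(|g|+L/k)$, which gives the bound on $\E\Delta^2$.
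\end{proof}

\section{A stochastic Riccati equation}\label{riccati}

In this section we prove Proposition \ref{early}. Let $r\geq4$ be a large even integer. We follow the tuples $(z)$, $(z,\overline w)$, and $(z,\overline z,\dots,z,\overline z)$ of length $r$, for all $z,w\in\cZ$. For each of them put $X_k:=\sigma S_k/k$.

Define events $\cA_k\in\cF_k$ and error terms $\cE_k$ recursively, starting from $\cE_N:=0$. The event $\cA_k$ asserts that all steps $m>k$ are good, and that
$$L_m\leq\sqrt m,\qquad\|\cE_m\|\leq m^{-1/3}$$
for all $m\geq k$ and all our tuples. Let $\cA_k^+$ be the event that $\cA_k$ holds and step $k$ is good, and set
\begin{equation}\label{error}
\cE_{k-1}:=\cE_k+1_{\cA_k^+}\Big(X_{k-1}-X_k-\frac{X_k^2-X_k}{k-1}\Big).
\end{equation}
Thus, until the process is stopped, $X_k$ solves a perturbed Riccati recursion. We use the following deterministic fact, which is proved in Appendix \ref{app}.

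\begin{lemma}[Riccati recursion]\label{ode}
Let $\mathcal K$ be a compact set of $1\times1$ or $2\times2$ matrices with no eigenvalue in $[1,\infty)$, and let $k_1$ be large depending on $\mathcal K$. Suppose that $X_M\in\mathcal K$, that $\|\cE_k\|\leq k^{-1/3}$ for $k_1\leq k\leq M$, and that
$$X_{k-1}-X_k=\frac{X_k^2-X_k}{k-1}+\cE_{k-1}-\cE_k\qquad(k_1<k\leq M).$$
Then $\|X_k\|\ll_{\mathcal K}(k/M)^{1/2}+k^{-1/3}$ for $k_1\leq k\leq M$. If $\|X_M\|\leq\frac1{10}$, then in fact $\|X_k\|\leq\|X_M\|(k/M)^{1/2}+O(k^{-1/3})$.
\end{lemma}

\subsection{Deterministic consequences}
Let $k\geq k_0$ with $k_0$ large, and suppose that $\cA_k$ holds. Put
$$\varrho_k:=(k/N)^{1/2}+k^{-1/3},\qquad\gamma_k:=\varrho_k^{1/r},$$
and note that $\sum_k\gamma_k/k=O(1)$. Write $\kappa_z:=(1-|z|^2/d)^{1/2}=((d-1)b/a)^{1/2}$. We read the initial values from \eqref{initial}.

For the tuple $(z)$,
$$X_N=\begin{pmatrix}z&-\sqrt{d-1}\,\kappa_z\\\sqrt{d-1}\,\kappa_z&\overline z\end{pmatrix},$$
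which has no real eigenvalue. Lemma \ref{ode} gives
\begin{equation}\label{mean}
\E_kp_k\ll\varrho_k/k.
\end{equation}

For the tuple of length $r$ we have $\|X_N\|\leq2d\theta_0^r\leq\frac1{10}$. Hence
\begin{equation}\label{high}
\frac1k\sum_{l,m}|H_{lm}|^r\leq8d\theta_0^r(k/N)^{1/2}+O(k^{-1/3}).
\end{equation}
Interpolating with the bound $\|H\|_{HS}^2\ll k$, we get
\begin{equation}\label{third}
\frac1k\sum_{l,m}(|H_{lm}|^3+|H_{lm}|^4)\ll\gamma_k.
\end{equation}

For the tuple $(z,\overline w)$, the matrix $S_N/N$ has both diagonal entries equal to $\kappa_z\kappa_w$, and its upper right entry is $\overline zw/d$. Therefore
\begin{equation}\label{start}
g_N=\tfrac12(\kappa_z-\kappa_w)^2+\tfrac1{2d}|z-w|^2\asymp|z-w|^2,\qquad\omega_N\ll|z-w|,
\end{equation}
and $-h_N$ is bounded above by a constant less than $1$. Apart from the increments of $\cE$, the recursion for $\omega$ and $h$ reads
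$$\omega_{k-1}-\omega_k=-\frac{(g_k+h_k)\omega_k}{k-1},\qquad h_{k-1}-h_k=\frac{-h_k-h_k^2+|\omega_k|^2}{k-1}.$$
Let $\underline h$ solve the second recursion, with the same initial value and the same error terms, but without $|\omega_k|^2$. Lemma \ref{ode}, applied to $-\underline h$, gives $\underline h_k\ll\varrho_k$. Moreover
$$h_{k-1}-\underline h_{k-1}=\Big(1-\frac{1+h_k+\underline h_k}{k-1}\Big)(h_k-\underline h_k)+\frac{|\omega_k|^2}{k-1}.$$
It follows that $0\leq h_k-\underline h_k\ll\max_{m\geq k}|\omega_m|^2$.

Together with \eqref{gpos}, this shows that $g_k+h_k\geq-O(\varrho_k)$. So the products of the multipliers in the recursion for $\omega$ are $O(1)$. Subtracting the error term from $\omega$ and solving the linear recursion, we obtain
\begin{equation}\label{omega}
\omega_k\ll|z-w|+\|\cE_k\|+\sum_{m>k}\frac{\|\cE_m\|}m\ll|z-w|+k^{-1/3},\qquad h_k\ll\varrho_k+|z-w|^2.
\end{equation}

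\subsection{The process is rarely stopped}

\begin{lemma}[Stability]\label{stable}
Let $\eps>0$. If $r$ is large depending on $\eps$, and $k_0$ is large depending on $\eps$ and $r$, then $\P(\cA_{k_0})\geq1-\eps$. Moreover, for $k\geq k_0$,
\begin{equation}\label{moments}
\E1_{\cA_k}L_k\ll1,\qquad\E\max_{m\geq k}\|\cE_m\|\ll k^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Put $u_k:=\E1_{\cA_{k+1}^+}Y_k$ and $u_N:=0$. By Lemma \ref{diag} and \eqref{third},
$$u_{k-1}\leq\Big(1-\frac1{2k}+O\Big(\frac{\gamma_k}k\Big)\Big)u_k+O\Big(\frac1k\Big).$$
Hence $u_k\ll\sum_{m>k}(k/m)^{1/2}m^{-1}\ll1$. The same argument, using this bound and \eqref{omega} with $w=z$, gives $\E1_{\cA^+_{k+1}}I_k^2\ll1$. So $\hat L_k:=1_{\cA_{k+1}^+}L_k$ has mean $O(1)$. Lemma \ref{diag} also gives $\E_k\hat L_{k-1}\leq(1+O(1/k))\hat L_k$. By the maximal inequality for non-negative supermartingales, the probability that $\hat L_m>\sqrt m$ for some $m\in[k,2k]$ is $O(k^{-1/2})$.

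The increment in \eqref{error} equals
$$\frac{1_{\cA_k^+}}{k-1}\,\sigma\Big(S_{k-1}-S_k+\frac{2S_k}k-\frac{S_k\sigma S_k}{k^2}\Big).$$
By Lemma \ref{block}, this is a martingale difference of mean square $O(k^{-2})$ plus a term of expected norm $O(k^{-3/2})$. Doob's inequality gives the second bound in \eqref{moments}. In particular, the probability that $\|\cE_m\|>m^{-1/3}$ for some $m\in[k,2k]$ is $O(k^{-1/6})$.

Summing over dyadic ranges, these two ways of stopping have total probability $O(k_0^{-1/6})$. It remains to consider steps that are not good. On $\cA_k$ we have $\E_ky_i^2y_j^2\leq L_kk^{-3/2}$. We bound the probability that $|p_k|>\theta$ by Markov's inequality and \eqref{high}. This gives
$$\sum_{k>k_0}\P(\cA_k\setminus\cA_k^+)\leq16d|\cZ|(\theta_0/\theta)^r+O(k_0^{-1/3}).$$
The claim follows by choosing first $r$ and then $k_0$.
\end{proof}

\subsection{The covariance}

\begin{lemma}\label{cov}
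Let $z,w\in\cZ$. On $\cA_{k_0}$, outside an event of probability $o(1)$,
$$\sum_{k=1}^N\frac{\beta_k(z,w)}k=\frac12\lambda(z,w)+O(\log^{1/4}n).$$
\end{lemma}

\begin{proof}
The bound $\beta_k=O(1)$ always holds. Passing to subsequences, we may assume that $|z-w|$ converges.

Suppose first that the limit is positive. The eigenvalues of $X_N$ are
$$\Re(\overline zw/d)\pm\big(\kappa_z^2\kappa_w^2-(\Im(\overline zw/d))^2\big)^{1/2},$$
and the real ones are at most $1-g_N$. By \eqref{start} and Lemma \ref{ode}, $\beta_k\ll\varrho_k$. The sum is then $O(1)$, as is $\lambda(z,w)$.

Now suppose that $|z-w|\to0$, and put $k_*:=N|z-w|^2+\log^6n$. By \eqref{moments}, Markov's inequality and a dyadic decomposition, with probability $1-o(1)$ we have
$$\sum_{k>k_0}1_{\cA_k}\frac{L_k}k\leq\log^2n,\qquad\|\cE_k\|\leq k^{-1/2}\log^2n\quad(k\geq k_0).$$
On $\cA_{k_0}$, \eqref{omega} then gives $\sum_{k>k_0}|\omega_k|^2\ll k_*$.

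With $\Delta_m$ as in Lemma \ref{unstable}, let $V_k:=\sum_{m>k}1_{\cA_m}(\Delta_m-\E_m\Delta_m)$, and let $\langle V\rangle_k$ be its conditional variance. The increments are bounded, so $\exp(\pm cV_k-c^2\langle V\rangle_k)$ are supermartingales for any small constant $c>0$. Thus, with probability $1-o(1)$, we have $|V_k|\leq c\langle V\rangle_k+\log n$ for all $k$. For small $c$, Lemma \ref{unstable} now yields
\begin{equation}\label{sandwich}
Ng_N-2\sum_{m>k}g_m^2-O(\log^2n)\leq kg_k\leq O(k_*)\qquad(k\geq k_0).
\end{equation}
In view of \eqref{gpos}, we get $g_k\ll k_*/k+k^{-1/2}$. By \eqref{beta} and \eqref{omega}, $\beta_k=\frac12+O(k_*/k+\varrho_k)$ for $k\geq k_*$. Therefore
$$\sum_{k\geq k_*}\frac{\beta_k}k=\frac12\log\frac N{k_*}+O(1)=\frac12\lambda(z,w)+O(\log\log n).$$

If $N|z-w|^2\leq\log^6n$, the remaining terms contribute $O(\log\log n)$. Otherwise $Ng_N\asymp k_*$, and we take $M:=\lceil Ck_*\rceil$ for a large constant $C$. Then $\sum_{m>M}g_m^2\ll k_*/C+\log n$, so \eqref{sandwich} shows that $c'\leq g_M\leq\frac12$ for some constant $c'>0$. Also $\omega_M,h_M=o(1)$ by \eqref{omega}. The eigenvalues of $X_M$ are thus $1-g_M+o(1)$ and $o(1)$. Lemma \ref{ode}, started at $M$, shows that the remaining terms contribute $O(1)$.
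\end{proof}

\begin{proof}[Proof of Proposition \ref{early}]
At a good step,
$$\tfrac12\log\rho_k=-\Re p_k-\tfrac12\Re p_k^2-\tfrac12y_iy_j+O(|p_k|^3+|p_k||y_iy_j|+y_i^2y_j^2).$$
On $\cA_k$, the error term has conditional mean $O(\gamma_k/k+L_kk^{-3/2})$, by \eqref{third}. The variable $y_iy_j$ has conditional mean $-I_k^2/k^2$ and conditional second moment at most $L_kk^{-3/2}$. The variable $\Re p_k^2$ has conditional mean $\beta_k(z,\overline z)/k$ and conditional second moment $O(\gamma_k/k)$. Finally, $\E_kp_k$ obeys \eqref{mean}.

By \eqref{moments}, all these bounds are summable in expectation. So on $\cA_{k_0}$,
$$\tfrac12\sum_{k>k_0}\log\rho_k-\cM(z)+\tfrac12\sum_k\frac{\beta_k(z,\overline z)}k$$
is bounded in probability. Also $\E_kp_k\ll1/k$ always, and
$$\E_k\Re p_k(z)\Re p_k(w)=\frac{\beta_k(z,w)+\beta_k(z,\overline w)}{2k}.$$
Both \eqref{early1} and \eqref{early2} now follow from Lemmas \ref{stable} and \ref{cov}.
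\end{proof}

\section{Gaussianity of approximate eigenvectors}

In this section we prove Proposition \ref{waves}. The letters $X,Y,J,r$ have new meanings here. We write $\Ent$, $\ent$ and $\MI$ for Shannon entropy, differential entropy and mutual information.

\subsection{An entropy inequality}
Put $c_0:=db$ and $c_1=\dots=c_d:=a$, so that $\sum_tc_t=d$. Equip $\C^{d+1}$ with the norm $(\sum_tc_t|x_t|^2)^{1/2}$, and let
$$r(x):=x_1+\dots+x_d-zx_0,\qquad\mathcal L:=\ker r.$$
Let $G$ be the standard complex gaussian vector in $\mathcal L$. It is obtained by conditioning independent gaussians of variances $1/c_t$ on $r=0$. Before the conditioning, $r$ has variance $1/ab$, by \eqref{ab}. It follows that
$$\E|G_t|^2=1\quad(0\leq t\leq d),\qquad\E G_1\overline{G_2}=\kappa:=-b/a\in(-1,0).$$

The geometric Brascamp--Lieb inequality (\cite{ball,barthe}; see \cite[Proposition 2.8]{BCCT}) states the following. If $B_t$ are linear maps between Euclidean spaces with $B_tB_t^*=1$ and $\sum_tc_tB_t^*B_t=1$, then $\int\prod_tf_t(B_tx)^{c_t}\,dx\leq1$ for all probability densities $f_t$. Equality holds for standard gaussians. By the above computation, this applies to the coordinate maps on $\mathcal L$.

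Evaluating the gaussian case, and translating the $f_t$, we find that for every $w\in\C$
$$\int\prod_tf_t(x_t)^{c_t}\,\delta(r(x)-w)\,dx\leq\frac{ab}{db\,a^d}=e^{-2U(z)}.$$
Let $X$ be a random vector in $\C^{d+1}$ with a bounded, compactly supported density. Integrate the last inequality against the density of $r(X)$, with $f_t$ the density of $X_t$. Jensen's inequality, as in \cite{CC}, then gives
$$\mathfrak d(X):=\ent(r(X))+\sum_tc_t\ent(X_t)-\ent(X)-2U(z)\geq0.$$
Applying this conditionally on another random variable $\Omega$, we obtain
\begin{equation}\label{ribbon}
\mathfrak d(X)\geq\sum_tc_t\MI(X_t;\Omega)-\MI(X;\Omega).
\end{equation}

\subsection{Counting approximate eigenvectors}
Suppose that no neighborhood of $\nu$ has the property in Proposition \ref{waves}. We show that $\nu$ is a product of centered gaussians. Let $\eta>0$ be small, and write $o_*(1)$ for quantities that tend to zero with $\eta$. Implied constants may depend on $\nu$ but not on $\eta$.

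Since $\nu$ has finite second moments, there is $R\geq1$ such that both marginals give mass at most $\eta^8/R^2$ to $\{|x|\geq R\}$. Take a pair $\psi,\chi$ as in the proposition, for a sufficiently small neighborhood of $\nu$, and replace all coordinates of magnitude at least $R$ by zero. For large $n$, the new pair obeys
\begin{equation}\label{approx}
\|\psi\|,\|\chi\|\ll\sqrt n,\qquad\|(A-z)\psi\|,\|(A^T-z)\chi\|\leq\eta^3\sqrt n,
\end{equation}
and its edge distribution is within $O(\eta)$ of $\nu$ in the bounded Lipschitz metric. Such a pair exists with probability bounded away from zero, along a subsequence of $n$.

The digraph converges locally to the oriented regular tree. Hence the $*$-moments of $A$ converge in probability to those of a sum of $d$ free Haar unitaries. The Brown measure of this sum is the oriented Kesten--McKay law \cite[Example 5.5]{HL}, so the Fuglede--Kadison determinant of its shift by $z$ is $e^{U(z)}$. By monotone convergence in $\eta$, with probability $1-o(1)$,
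$$\det\big((A-z)^*(A-z)+\eta^2\big)\leq\exp\big(n(2U(z)+o_*(1))\big).$$
On this event the ellipsoid
$$\{\xi\in\C^n:\|(A-z)\xi\|^2+\eta^2\|\xi\|^2\leq\eta^4n\}$$
has volume at least $\exp(n(\log(\pi e\eta^4)-2U(z)-o_*(1)))$. The same holds with $A^T$ in place of $A$.

Add arbitrary elements of the two ellipsoids to $\psi$ and $\chi$, and round the coordinates to the square lattice of mesh $\eta^3$. The resulting lattice pairs still have norms $O(\sqrt n)$ and edge distribution within $O(\eta)$ of $\nu$. Their two residuals in \eqref{approx} are at most $\eta^2(1+O(\eta))\sqrt n$. Along our subsequence, the expected number of lattice pairs with these properties is therefore at least
\begin{equation}\label{lower}
\exp\big(n(2\log(\pi e\eta^4)-4U(z)-4\log\eta^3-o_*(1))\big).
\end{equation}

We now bound this expectation from above. Attach to each vertex $v$ a label $(X,Y)\in\C^{d+1}\times\C^{d+1}$. Here $X_0=\psi_v$ and $Y_0=\chi_v$. For $t\geq1$, $X_t$ is the value of $\psi$ across the $t$th row stub of $v$, and $Y_t$ is the value of $\chi$ across the $t$th column stub. Mark the $t$th row stub by $(X_t,Y_0)$ and the $t$th column stub by $(X_0,Y_t)$. Matched stubs have equal marks. Let $\tau$ be the empirical law of the labels, and $\bar\tau$ that of the marks, which is the edge distribution.

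Because the second moments are bounded, $\tau$ is supported on $O_\eta(n^{1-c})$ lattice points of polynomial size, for some $c=c(d)>0$. So there are only $e^{o(n)}$ possible $\tau$. For each of them there are at most $e^{n\Ent(\tau)}$ labelings. The probability that the matching respects the marks of a given labeling is
$$\frac1{N!}\prod_x(N\bar\tau(x))!=e^{-N\Ent(\bar\tau)+o(n)}.$$
Hence for some admissible $\tau$, the quantity $e^{n(\Ent(\tau)-d\Ent(\bar\tau))}$ is at least \eqref{lower}.

Symmetrize $\tau$ under permutations of $X_1,\dots,X_d$ and of $Y_1,\dots,Y_d$, which does not decrease its entropy. Then spread each coordinate independently and uniformly over its lattice cell. This adds $2\log\eta^3$ of entropy for each complex coordinate. We obtain random vectors $X,Y$ with second moments $O(1)$. All the pairs $(X_t,Y_0)$ and $(X_0,Y_t)$ with $t\geq1$ have the same law, which is within $O(\eta)$ of $\nu$, and
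$$\ent(X,Y)-d\,\ent(X_1,Y_0)\geq2\log(\pi e\eta^4)-4U(z)-o_*(1).$$
Furthermore, $r(X)$ and $r(Y)$ have mean square at most $\eta^4(1+O(\eta))$. Each of them therefore has entropy at most $\log(\pi e\eta^4)+O(\eta)$. With $J:=\MI(X_1;Y_0)$, we conclude that
\begin{equation}\label{deficit}
\mathfrak d(X)+\mathfrak d(Y)+\MI(X;Y)-dJ\leq o_*(1).
\end{equation}

\subsection{Independence}
Put $J':=\MI(X_0;Y)\geq J$. By \eqref{ribbon} with $\Omega=Y$,
$$\mathfrak d(X)+\MI(X;Y)\geq dbJ'+daJ.$$
Inserting this in \eqref{deficit} gives $\mathfrak d(Y)+db(J'-J)\leq o_*(1)$. Thus $\mathfrak d(Y)$ and $J'-J$ are $o_*(1)$. By symmetry, $\mathfrak d(X)=o_*(1)$.

Next apply \eqref{ribbon} to $Y$, with $\Omega=X_0$. This gives
$$\mathfrak d(Y)\geq daJ-J'=(da-1)J-o_*(1).$$
As $da>1$, we get $J=o_*(1)$. By Pinsker's inequality, $\nu$ is a product measure.

\subsection{Gaussianity}
Let $\Pi$ be the orthogonal projection onto $\mathcal L$, and take $\Omega:=\Pi X+G$ with $G$ independent of $X$. The Brascamp--Lieb inequality on $\mathcal L$ and Jensen's inequality give
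$$\MI(X;\Omega)=\ent(\Omega)-\ent(G)\leq\sum_tc_t(\ent(\Omega_t)-\ent(G_t)).$$
So by \eqref{ribbon},
$$\sum_tc_t\big(\MI(X_t;\Omega)-\ent(\Omega_t)+\ent(G_t)\big)\leq o_*(1).$$

Let $\eta\to0$ along a sequence for which $X$ converges in law, and call the limit $X$ again. It takes values in $\mathcal L$, and each of its coordinates is distributed as the first marginal of $\nu$. Mutual information is weakly lower semicontinuous. Entropy is weakly upper semicontinuous under a bound on second moments. Hence
$$\sum_tc_t\big(\MI(X_t;X+G)-\MI(X_t;X_t+G_t)\big)\leq0.$$
Each summand is non-negative, so each vanishes. In particular, $X+G$ is conditionally independent of $X_1$ given $X_1+G_1$.

Let $Z:=(X_2+G_2)-\kappa(X_1+G_1)$. Since $G_2-\kappa G_1$ is independent of $G_1$, the variable $Z$ is also conditionally independent of $X_1+G_1$ given $X_1$. The conditional law of $Z$ given $(X_1,X_1+G_1)$ is thus a function of either variable alone. The joint law of these two variables is equivalent to the product of their laws, so this conditional law is constant. Hence $Z$ is independent of $X_1$. Dividing by the characteristic function of $G_2-\kappa G_1$, we see that $V:=X_2-\kappa X_1$ is independent of $X_1$.

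By symmetry, $X_1-\kappa X_2=(1-\kappa^2)X_1-\kappa V$ is independent of $X_2=\kappa X_1+V$. The Darmois--Skitovich theorem \cite{KLR} states that if two linear forms in independent real variables are independent, and all their coefficients are non-zero, then the variables are gaussian. Applying it to each real linear functional of $X_1$ and $V$, we find that $X_1$ is gaussian. It is centered, because $r(X)=0$ gives $(d-z)\E X_1=0$. The same argument applies to $Y$, and Proposition \ref{waves} follows.

\section{The last pivots}

We now prove Proposition \ref{late}. Passing to a subsequence, we may assume that the point under consideration converges to some $z\in\cD$.

\subsection{A limiting object}
Regard $P_k$ as a matrix on $\C^{2k}$, with coordinates $i_1,j_1,\dots,i_k,j_k$. Given $\cF_k$, the orderings $i_1,\dots,i_k$ and $j_1,\dots,j_k$ are independent and uniform.

If $P_k\neq0$, Lemma \ref{schur} extends each $u\in\C^{2k}$ to a vector $\hat u$ on all the stubs. For $m>k$, let $T_{k,m}$ be the linear map $u\mapsto(\hat u_{i_m},\hat u_{j_m})$. If $P_k=0$, put $T_{k,m}:=0$. Let $\mu_k$ be the empirical distribution of the $T_{k,m}$ for $k<m\leq N$. Given $P_k$ and $\mu_k$, the sequence $T_{k,k+1},T_{k,k+2},\dots$ is a sample without replacement from $\mu_k$.

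We let the $T_{k,m}$ take values in the one-point compactification of the space of matrices. Along a further subsequence, all the $P_k,\mu_k,T_{k,m}$ converge jointly in law. By Skorokhod's theorem we may assume that they converge almost surely. From now on these symbols, and the pivots $\rho_k$, denote the limits. Given $(P_k,\mu_k)$, the $T_{k,m}$ are now independent with law $\mu_k$. The identity \eqref{minor} remains valid.

Let $\Omega_k$ be the event that $\rho_K>0$ for all $K>k$. By \eqref{minor}, it is invariant under finite permutations of the edges $e_m$ with $m>k$. On $\Omega_k$, the recursion \eqref{rec} and the extension formula hold in the limit for all steps $K>k$, by continuity. In particular, the $T_{k,m}$ are finite. Lemma \ref{stable} has the following consequences.
\begin{itemize}
\item[(a)] Almost surely $\rho_K\geq\frac12(1-\theta)^2$ for all large $K$. More precisely, for any $\eps>0$ this holds for all $K>k$ with probability at least $1-\eps$, once $k$ is large. In particular $\P(\Omega_k)\to1$.
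\item[(b)] For each $k$, the top left $2k\times2k$ corner of $P_K$ tends to $D$ in probability as $K\to\infty$. Indeed, on $\cA_K$ the corresponding corner of $H_K$ has conditional mean square $O_k(L_K/K)=O_k(K^{-1/2})$, because the ordering of the stubs is uniform.
\end{itemize}

For $x\in\ran P_k$, $\zeta\in\ker P_k$ and $m>k$, define
$$x(e_m):=\frac{\hat x_{i_m}}{\sqrt b}=\frac{\hat x_{j_m}}{\sqrt a},\qquad\zeta(e_m):=\sqrt a\,\overline{\hat\zeta_{j_m}}=-\sqrt b\,\overline{\hat\zeta_{i_m}}.$$
These are functions of $T_{k,m}$. We write $x(e),\zeta(e)$ for the same functions of a sample from $\mu_k$.

\begin{lemma}[No atoms]\label{atoms}
Almost surely on $\Omega_k$, the following holds. For all $x\in\ran P_k$ and $\zeta\in\ker P_k$, not both zero, the law of $x(e)+\zeta(e)$ under $\mu_k$ has no atoms.
\end{lemma}

\begin{proof}
The extension across step $m$ is the map $\Gamma H_{B\circ}$. On $\Omega_k$ these maps are uniformly bounded in $m$, by (a). Hence
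$$\sup_m\frac{\|T_{k,m}\|^2}{1+\sum_{k<m'<m}\|T_{k,m'}\|^2}<\infty.$$
By Lemma \ref{kesten} below, applied conditionally on $\mu_k$, the measure $\mu_k$ has finite second moments almost surely on $\Omega_k$.

Return for a moment to finite $n$. By \eqref{star}, $\hat x/\sqrt b$ takes a constant value $\psi_v$ on the column stubs of each vertex $v$. Moreover $(A\psi)_v=z\psi_v$ unless $v$ has an unmatched row stub. Similarly, $\sqrt a\,\overline{\hat\zeta}$ takes a constant value $\chi_v$ on the row stubs of $v$, since $\hat\zeta$ is orthogonal to the zero-sum vectors. Orthogonality to $u_v$ gives $(A^T\chi)_v=z\chi_v$ unless $v$ has an unmatched column stub. The edge distribution of $\psi,\chi$ is within $O(k/N)$ of the law of $(x(e),\zeta(e))$.

Countably many of the neighborhoods in Proposition \ref{waves} cover all the measures to which it applies. Almost surely, the conclusion for each of them holds for infinitely many $n$. Every limiting pair $x,\zeta$ is a limit of such pairs at finite $n$. It follows that $x(e)$ and $\zeta(e)$ are independent centered gaussians under $\mu_k$, simultaneously for all $x,\zeta$.

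It remains to show that $x(e)$ vanishes $\mu_k$-almost everywhere only if $x=0$, and likewise for $\zeta$. If it does, then $x$ extended by zeros lies in $\ran P_K$ for every $K$. By (b), $\|x\|^2=\langle x,Dx\rangle\leq a\|x\|^2$, so $x=0$. In the same way, $\zeta(e)=0$ forces $\langle\zeta,D\zeta\rangle=0$, so $\zeta=0$.
\end{proof}

Given $(P_k,\mu_k)$, the map $T_{k,k+1}$ has law $\mu_k$. So if $x\in\ran P_k$, $\zeta\in\ker P_k$ and $t\in\C$ are measurable functions of $P_k$, then
\begin{equation}\label{generic}
\P\big(\Omega_k,\ (x,\zeta)\neq0,\ x(e_{k+1})+\zeta(e_{k+1})=t\big)=0.
\end{equation}

\subsection{Switching two edges}
Let $\partial:\ran P_K\to\C^K$ be the map in \eqref{angles}. On $\Omega_k$ it is a map between spaces of dimension $K$, for every $K\geq k$. By Lemma \ref{schur}, the dimension of its kernel does not depend on $K$. By the computation in \eqref{angles}, this dimension is zero precisely when $\rho_1\cdots\rho_k>0$.

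We record the dual description. Suppose that $\zeta\in\ker P_K$ lies in $\ker W$ on the edges $e_m$ with $k<m\leq K$. Then it is the extension of a vector in $\ker P_k$, and for these $m$
\begin{equation}\label{dual}
\overline{\zeta_{i_m}}x_{i_m}+\overline{\zeta_{j_m}}x_{j_m}=\zeta(e_m)(\partial x)_m.
\end{equation}

Let $c:=\dim\ker\partial$ at $K=k+2$. Let $c'$ be the same quantity after the stubs $j_{k+1}$ and $j_{k+2}$ are exchanged. The pair $(c,c')$ is exchangeable. Up to the order of the coordinates, the exchange replaces $\partial$ by the rank one perturbation
$$\partial'x=\partial x+\frac{x_{i_{k+1}}-x_{i_{k+2}}}{\sqrt b}(\delta_{k+1}-\delta_{k+2}),$$
where $\delta_m$ are the standard basis vectors of $\C^K$.

\begin{lemma}\label{switch}
Almost surely on $\Omega_k$, one has $c'=\max(c-1,0)$.
\end{lemma}

\begin{proof}
Suppose that $c\geq1$. Choose non-zero vectors $x\in\ran P_k\cap\ran W$ and $\zeta\in\ker P_k\cap\ker W$, measurably in $P_k$. The extension of $x$ lies in $\ker\partial$. By \eqref{dual}, the extension of $\zeta$ gives a functional that annihilates the range of $\partial$, and whose coefficients at $k+1,k+2$ are $\zeta(e_{k+1}),\zeta(e_{k+2})$. By \eqref{generic} at level $k+1$, almost surely
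$$x(e_{k+1})\neq x(e_{k+2}),\qquad\zeta(e_{k+1})\neq\zeta(e_{k+2}).$$
The perturbation therefore raises the rank by one.

Now suppose that $c=0$. Put $G(m,m'):=(\partial^{-1}\delta_{m'})_{i_m}/\sqrt b$, which does not depend on $K\geq\max(k,m,m')$. Then $\det\partial'/\det\partial=F(k+1,k+2)$, where
$$F(m,m'):=1+G(m,m)+G(m',m')-G(m,m')-G(m',m).$$
We claim that
\begin{equation}\label{diff}
F(k+2,k+3)-F(k+1,k+3)=x(e_{k+3})+\zeta(e_{k+3})-t,
\end{equation}
where $x\neq0$, $\zeta$ and $t$ are functions of $P_{k+2}$. Indeed, take $t:=G(k+1,k+1)-G(k+2,k+2)$ and $x:=\partial^{-1}(\delta_{k+1}-\delta_{k+2})$. Take $\zeta$ to represent the functional
$$x'\mapsto\sum_{m\leq K}\big(G(k+1,m)-G(k+2,m)\big)(\partial x')_m-\frac{x'_{i_{k+1}}-x'_{i_{k+2}}}{\sqrt b},$$
which vanishes on $\ran P_K$. The vector for $K=k+3$ extends the one for $K=k+2$. So \eqref{dual} gives $\zeta(e_{k+3})=G(k+1,k+3)-G(k+2,k+3)$, and \eqref{diff} follows.

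By \eqref{generic} at level $k+2$, the quantity \eqref{diff} is almost surely non-zero. Now consider the events
$$\Omega_k\cap\{c=0\}\cap\{F(m,k+1)=0\},\qquad m\geq k+2.$$
By invariance under permutations of the edges, they all have the same probability, and by what we have just shown they are almost surely disjoint. There are infinitely many of them, so each is a null event. Since $F$ is symmetric, $c'=0$ almost surely.
\end{proof}

By Lemma \ref{switch} and exchangeability,
$$\P(\Omega_k,\ c\geq1)\leq\P(c'<c)=\P(c'>c)\leq\P(\Omega_k^c).$$
So in the limit, $\P(\rho_1\cdots\rho_k=0)\leq2\P(\Omega_k^c)$. By (a), this is at most $\eps$ once $k$ is large, with a threshold that does not depend on the subsequence. The products $\rho_1\cdots\rho_k$ at finite $n$ converge almost surely to their limit, and Proposition \ref{late} follows. This completes the proofs of Theorems \ref{main} and \ref{field}.

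\appendix
\section{Two elementary lemmas}\label{app}

\begin{proof}[Proof of Lemma \ref{ode}]
Put $Z_k:=X_k-\cE_k$. As long as $Z_k$ stays bounded,
\begin{equation}\label{euler}
Z_{k-1}=Z_k+\frac{Z_k^2-Z_k}{k-1}+O(k^{-4/3}).
\end{equation}
If $\|Z_k\|\leq\frac14$, then
$$\|Z_{k-1}\|\leq\Big(1-\frac3{4(k-1)}\Big)\|Z_k\|+O(k^{-4/3})\leq\Big(\frac{k-1}k\Big)^{1/2}\|Z_k\|+O(k^{-4/3}).$$
The second claim follows by induction.

In general, \eqref{euler} is an Euler scheme for $\dot Z=Z^2-Z$. The solution of this equation with initial value $X$ is
$$Z(t)=e^{-t}X\big(1-(1-e^{-t})X\big)^{-1}.$$
It is bounded and tends to zero, uniformly for $X\in\mathcal K$. Choose a time $t_0$ at which its norm is at most $\frac1{20}$. By Gronwall's inequality, the scheme stays within $O_{\mathcal K}(k_1^{-1/3})$ of the solution up to time $t_0$. After that time the second claim applies.
\end{proof}

The next lemma is a form of a result of Kesten \cite{kesten}. We include a proof.

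\begin{lemma}\label{kesten}
Let $V_1,V_2,\dots$ be independent copies of a random variable $V\geq0$ with $\E V=\infty$, and put $S_m:=1+V_1+\dots+V_m$. Then $\sup_mV_{m+1}/S_m=\infty$ almost surely.
\end{lemma}

\begin{proof}
Fix $C>0$, and let $E$ be the event that $V_{m+1}\leq CS_m$ for all $m\geq0$. Put $f(t):=\E\min(V,t)$ and $\varphi(t):=f'(Ct)/f(Ct)$, where $f'(t)=\P(V>t)$. The function $\varphi$ is non-increasing, and $\int_1^\infty\varphi=\infty$ because $f$ is unbounded.

By the conditional Borel--Cantelli lemma, $\sum_mf'(CS_m)<\infty$ almost surely on $E$. The terms of this series are the conditional means of the non-negative variables $\min(V_{m+1},CS_m)\varphi(S_m)$. These variables therefore also have a finite sum, almost surely on $E$. But on $E$ their sum equals
$$\sum_m(S_{m+1}-S_m)\varphi(S_m)\geq\int_1^\infty\varphi=\infty,$$
since $S_m\to\infty$ almost surely. Hence $\P(E)=0$.
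\end{proof}

\end{document}
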